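\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\poly}{\mathrm{poly}}

\title{\bf\Large Tight Bounds for Combing a Linkage in an Annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The Linkage Combing Lemma of Golovach, Stamoulis, and Thilikos reroutes $k$ disjoint paths so that they pass the middle of a planar annulus only along prescribed rails. The numbers of cycles and rails that it requires depend on the \emph{linkage function}, the largest treewidth of a graph with a vital linkage of $k$ paths. This function was known to lie between $2^{\Omega(k)}$ and $2^{\poly(k)}$. We determine all three quantities up to the constant in the exponent. In every graph, $2^{\bigO(k^2)}$ cycles and rails suffice for combing. Neither number can be lowered to $2^{o(k^2)}$, however large the other one is. The linkage function is $2^{\Theta(k^2)}$. Our proof of the combing bound uses neither the Unique Linkage Theorem nor the Graph Minor Structure Theorem.
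\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Disjoint paths and irrelevant vertices}
The \textsc{Disjoint Paths} problem asks whether $k$ given pairs of terminals can be joined by disjoint paths. Such a family of paths is a \emph{linkage}, and linkages joining the same pairs are \emph{equivalent}. The algorithm of Robertson and Seymour~\cite{RS13} repeatedly deletes a vertex whose removal does not change the answer. Its correctness rests on the Unique Linkage Theorem~\cite{RS21,RS22}: if the treewidth is large in terms of $k$, then every linkage of $k$ paths is equivalent to one that misses some vertex.

\paragraph{The linkage function.}
A linkage is \emph{vital} if it contains all vertices and no other linkage is equivalent to it. Let $\ell(k)$ be the largest treewidth of a graph with a vital linkage of at most $k$ paths. The bound on $\ell$ in~\cite{RS21} is enormous, and it was lowered by Kawarabayashi and Wollan~\cite{KW}. For planar graphs the right order is $2^{\Theta(k)}$, by the upper bound of Adler et al.~\cite{AKKLST} and the lower bound of Adler and Krause~\cite{AK}. Mazoit~\cite{Maz}, building on work of Geelen, Huynh, and Richter~\cite{GHR}, obtained $2^{\bigO(k+g)}$ for Euler genus $g$. Recently Cavallaro, Gorsky, Kreutzer, Thilikos, and Wiederrecht~\cite{CGKTW} proved that $\ell(k)\le 2^{\poly(k)}$ for all graphs. To our knowledge, the best lower bound has remained the planar one.

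\subsection{Combing}
A \emph{railed annulus} is a planar part of a graph that contains concentric cycles crossed by disjoint radial paths, the \emph{rails}. Golovach, Stamoulis, and Thilikos~\cite{GST} proved that a linkage with terminals outside a large railed annulus can be rerouted so that it passes the central cycles only along a chosen set of rails. For ordinary linkages their theorem needs $\bigO(m^2)$ cycles and $\bigO(m)$ rails, where $m$ is the threshold of the Unique Linkage Theorem. With~\cite{CGKTW}, both numbers are $2^{\poly(k)}$. Recent applications and variants of combing appear in~\cite{BPP,BCW}.

\subsection{Our results}
We show that the correct exponent is quadratic. Formal statements are in Section~\ref{sec:results}.

\paragraph{Upper bounds.}
In every graph, $2^{\bigO(k^2)}$ cycles and rails suffice to comb $k$ paths (Theorem~\ref{thm:comb}). The proof does not assume any bound on $\ell$. Combined with the Flat Wall Theorem, it gives the Unique Linkage Theorem with threshold $2^{\bigO(k^2)}$ (Theorem~\ref{thm:ul}).

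\paragraph{Lower bounds.}
Combing requires $2^{\Omega(k^2)}$ cycles, however many rails are available, and $2^{\Omega(k^2)}$ rails, however many cycles are available. The same construction yields vital linkages in graphs of treewidth $2^{\Omega(k^2)}$ (Theorem~\ref{thm:low}). Therefore
\[\ell(k)=2^{\Theta(k^2)},\]
and the planar bound $2^{\bigO(k)}$ does not extend to all graphs.

\paragraph{Scope.}
The theorem of~\cite{GST} also covers paths that must stay at distance more than $r$ from each other, in graph classes that satisfy a reducibility hypothesis. We treat only $r=0$. The paper~\cite{CGKTW} also gives a finer bound, $\poly(k)\cdot2^{\poly(b)}$, in terms of the bidimensionality $b\le\sqrt{2k}$ of the terminals. Our upper bounds do not replace it, and our lower bound shows that the polynomial in its exponent has degree at least four.

\paragraph{Organization of the paper.}
Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} contains definitions and statements. The upper bounds are proved in Sections~\ref{sec:windows} and~\ref{sec:comb}, and the lower bounds in Section~\ref{sec:lower}.

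\section{Overview of the proofs}\label{sec:overview}

\paragraph{Windows.}
A \emph{window} is a grid whose rows are subpaths of the linkage. The rest of the linkage joins the ends of the rows by \emph{chords}, and parallel chords form \emph{bands}. For a vital linkage we show that there are $2^{\bigO(k\log k)}$ bands, and that only $\bigO(k^2)$ of them are wide. The reason for the second bound is that many wide bands supply $\binom k2$ movable crossings, which can realize any pattern. A theorem of~\cite{GHR} then shows that each wide band costs only a constant factor. So windows have order $2^{\bigO(k^2)}$.

\paragraph{Mountains and rivers.}
As in~\cite{GST}, we take a linkage that leaves the cycles as little as possible and study its mountains and rivers. In the absence of a large window, high mountains must branch at regular intervals. This creates exponentially many disjoint subgraphs of large treewidth, and from these we build a window after all. Hence mountains are low and rivers are few, and Menger's theorem moves the rivers onto the rails.

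\paragraph{The lower bound.}
In the example of~\cite{AK}, each new path doubles the number of parallel strands. We obtain a similar growth from each of $\Theta(k^2)$ small groups of \emph{crossings}. Our graph has exactly as many crossings as the pattern requires, so all of them must be used. The groups come in three shapes that cannot replace one another, and fetching them in rotation makes the number of strands grow like the Fibonacci numbers.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}
Graphs are finite and simple, and $[n]=\{1,\dots,n\}$. Throughout, $k\ge2$.

\paragraph{Linkages.}
A \emph{linkage} is a subgraph whose components are paths with at least one edge. Its \emph{size} is the number of paths, its \emph{terminals} are their ends, and its \emph{pattern} is the set of pairs of ends.

\paragraph{Railed annuli.}
Let $\Delta$ be a closed annulus. A graph $G$ is \emph{partially $\Delta$-embedded} if a subgraph of $G$ is drawn in $\Delta$ without crossings and contains every edge incident with a vertex in the interior of $\Delta$. (In~\cite{GST}, $\Delta$ must also separate its two sides. Our upper bound does not need this, and our examples satisfy it.)

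Let $p$ be odd. A \emph{$(p,q)$-railed annulus} consists of disjoint cycles $C_1,\dots,C_p$ and disjoint paths $P_1,\dots,P_q$, all drawn in $\Delta$. The cycles are concentric, in this order, with $C_1$ and $C_p$ bounding $\Delta$, and each $C_i\cap P_j$ is a non-empty path. For odd $s\le p$ and $I\subseteq[q]$, a linkage is \emph{$(s,I)$-confined} if its part in the closed annulus spanned by the $s$ central cycles is contained in $\bigcup_{i\in I}P_i$. It is \emph{$\Delta$-avoiding} if it has no terminal in $\Delta$.

\subsection{Main results}\label{sec:results}

\begin{theorem}\label{thm:comb}
There is a function $f(k)=2^{\bigO(k^2)}$ with the following property. Let $G$ be a partially $\Delta$-embedded graph with a $(p,q)$-railed annulus. Let $s\ge1$ be odd, $p\ge f(k)+s$, and $I\subseteq[q]$ with $|I|\ge f(k)$. Then every $\Delta$-avoiding linkage $L$ of size at most $k$ is equivalent to an $(s,I)$-confined linkage $\tilde L$ with $\tilde L\setminus\Delta\subseteq L\setminus\Delta$.
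\end{theorem}

\begin{theorem}\label{thm:ul}
There is a function $g(k)=2^{\bigO(k^2)}$ such that, in a graph of treewidth at least $g(k)$, every linkage of size at most $k$ is equivalent to one that misses a vertex. In particular, $\ell(k)<g(k)$.
\end{theorem}

\begin{theorem}\label{thm:low}
Let $n\ge1$, $k=15n+8$, and $M=2^{n^2}$.
\begin{enumerate}
\item[(a)] We have $\ell(k)\ge M$.
\item[(b)] For every odd $p$ with $3\le p\le M/2$ and every $q\ge3$, some graph has a $(p,q)$-railed annulus and a $\Delta$-avoiding linkage of size at most $k$ such that no equivalent linkage is $(1,[q])$-confined.
\item[(c)] For every odd $p\ge3$ and every $q\ge3$, some graph has a $(p,q)$-railed annulus and a $\Delta$-avoiding linkage of size $k$ such that no equivalent linkage is $(1,I)$-confined for any $I$ with $|I|<M$.
\end{enumerate}
\end{theorem}

\subsection{Tools}
Apart from textbook facts, Theorem~\ref{thm:comb} uses the following three results.

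\begin{proposition}[{\cite[Section 6]{RS13}}]\label{prop:clique}
There is an integer $c\ge3$ such that, in a graph with a $K_{ck}$-minor, every linkage of size at most $k$ is equivalent to one that misses a vertex.
\end{proposition}

We fix $t=ck$ for the rest of the paper.

\begin{proposition}[\cite{Sta}]\label{prop:skew}
A permutation that avoids the patterns $2143$ and $3412$ is the union of an increasing and a decreasing subsequence.
\end{proposition}

Surfaces are compact and connected, and may have boundary. An \emph{arc} of a surface is a simple curve that meets the boundary exactly in its two ends.

\begin{proposition}[\cite{GHR}]\label{prop:ghr}
Let $\gamma$ be a non-separating arc of a surface, and let $\mathcal L$ be a family of $K$ disjoint arcs with no end on $\gamma$. Some homeomorphism that fixes the boundary pointwise maps $\mathcal L$ to a family that meets $\gamma$ in at most $2K$ points.
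\end{proposition}

\section{Vital linkages have no large windows}\label{sec:windows}
In this section, $L$ is a vital linkage of size at most $k$ in a graph $H$. A \emph{rung} is an edge of $H$ not in $L$. Every rung joins two different paths of $L$, since otherwise it would be a shortcut. By Proposition~\ref{prop:clique}, $H$ has no $K_t$-minor.

\subsection{Bundles}
The double swap in our first lemma is the obstruction identified in~\cite{MWZ}.

\begin{lemma}\label{lem:mono}
Among any disjoint rungs between two paths of $L$, at least half have their ends in the same order on both paths, or at least half have them in opposite orders.
\end{lemma}
\begin{proof}
Four rungs forming the pattern $2143$ let the two paths swap places and then swap back, contradicting vitality. Reversing one path turns $3412$ into $2143$. Now apply Proposition~\ref{prop:skew}.
\end{proof}

\paragraph{Bundles and detours.}
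A \emph{bundle} of \emph{order} $j$ and \emph{length} $\beta$ consists of $j$ disjoint directed subpaths of $L$, its \emph{rows}, each partitioned into $\beta$ consecutive non-empty \emph{segments}. The $r$-th \emph{slab} is the graph formed by the $r$-th segments and all rungs between them. The \emph{shape} is the graph on the rows in which two rows are adjacent if every slab has a rung between them. The Cartesian product of the shape with a $\beta$-vertex path is a minor of $H$. Similar decompositions, with tokens moving along them, are used in~\cite{FKMPW}.

A \emph{detour} in a slab is a family of $j$ disjoint paths of the slab from the first vertices of the segments to the last vertices, other than the segments themselves. It induces a permutation of the rows. Two disjoint rungs between the same two segments \emph{cross} if their ends occur in opposite orders. Crossing rungs give a detour that induces a transposition.

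\begin{lemma}\label{lem:pump}
A bundle of order $j$ and length at least $j!$ has a slab without a detour. In any bundle, a permutation of order $d$ is induced by detours in fewer than $d$ slabs.
\end{lemma}
\begin{proof}
No non-empty set of detours in distinct slabs can have product the identity, since using them all would give a second linkage equivalent to $L$. This proves the second statement. For the first, two of the $j!+1$ initial products of any $j!$ permutations coincide.
\end{proof}

Let $\mathsf T$ be the tree formed by a path on $2t+1$ vertices and a pendant vertex attached to its middle.

\begin{lemma}\label{lem:shape}
The shape of a bundle of length at least $8t^3$ has no $K_{1,t}$-minor and no subgraph isomorphic to $\mathsf T$.
\end{lemma}
\begin{proof}
In both cases we find a $K_t$-minor in the product with a path. For $K_{1,t}$, let the $a$-th branch set consist of the row of the $a$-th leaf and the $a$-th vertex of the central row.

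For $\mathsf T$, put $t$ tokens on one arm. In a \emph{pass}, the tokens move one by one to the other arm, except that a chosen token $u$ waits on the pendant vertex and goes last. After one pass $u$ is at the front, so in a second pass it becomes adjacent to every other token. Two passes for each token take at most $8t^3$ single-edge moves. Make one move in each layer of the product. The trajectories of the tokens are the branch sets.
\end{proof}

A sequence of subpaths of $L$ is \emph{monotone} if its members are disjoint, lie on one path of $L$, and occur along it in their given order, in one of the two directions.

\begin{lemma}\label{lem:hom}
Let $(S_x^r)_{r\in[R]}$, for $x\in[m]$, be monotone sequences with $R\ge\beta(2m^2\beta)^m$. There are indices $r_1<\dots<r_\beta$, a bundle of length $\beta$, and a map $\rho$ from $[m]$ onto its rows, such that $S_x^{r_a}$ lies in the $a$-th segment of $\rho(x)$ for all $x$ and $a$.
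\end{lemma}
\begin{proof}
We use induction on $m$. Form $\lfloor R/\beta\rfloor$ blocks of $\beta$ consecutive indices. The \emph{hull} of $x$ in a block is the smallest subpath containing the members $S_x^r$ with $r$ in the block. If in some block the $m$ hulls are disjoint, take them as the rows.

Otherwise, the hulls of some pair $x\ne y$ meet in at least $R/(m^2\beta)\ge2$ blocks. The two sequences then run along the same path in the same direction, since opposite sequences have meeting hulls in at most one block. Choose one index from every second one of these blocks. A common point of the two hulls in a skipped block comes after $S_x^r\cup S_y^r$ for the earlier chosen indices $r$, and before it for the later ones. Hence the smallest subpaths containing $S_x^r\cup S_y^r$ form a monotone sequence. Replace $x$ and $y$ by this sequence and apply induction to the at least $R/(2m^2\beta)$ chosen indices.
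\end{proof}

\subsection{Windows, chords, and bands}
A \emph{window of order $n\ge2$} is a bundle of order $n$ and length $n$ whose shape has a spanning path. Fix a window. We call its rows \emph{strands} and number them $1,\dots,n$ along this path. The first and last vertices $i^-$ and $i^+$ of strand $i$ are its \emph{ports}. Place the ports on the boundary of a disk $D$ in the order $1^-,\dots,n^-,n^+,\dots,1^+$.

Delete the edges and inner vertices of the strands from the paths of $L$ that meet the window. What remains consists of \emph{chords}, each joining two ports, and \emph{stubs}, each joining a port to a terminal. A stub may be a single vertex. Let $k'\le k$ be the number of these paths. There are $2k'$ stubs and $n-k'$ chords.

A family of disjoint curves between ports is a \emph{routing} if, together with the stubs and some chords, it joins the terminals of these $k'$ paths as $L$ does.

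\begin{lemma}\label{lem:flex}
Every non-crossing matching on some of the ports of a set of consecutive strands is realized by disjoint paths that use only these strands and rungs between them. Consequently, every routing by arcs of $D$ uses all chords.
\end{lemma}
\begin{proof}
Contracting the segments gives a grid with $n$ columns, so each matched pair can have its own column. Join pairs of first ports in the first columns, inner pairs before outer ones, and treat pairs of last ports symmetrically. The other pairs preserve the order of the strands. Shift them one at a time in the remaining columns, starting from the top for those that move up and from the bottom for those that move down. A routing in $D$ that omits a chord would therefore give a second linkage equivalent to $L$.
\end{proof}

\paragraph{Bands.}
A \emph{gap} is a pair of cyclically consecutive ports. No chord joins the two ports of a gap, because consecutive strands lie on different paths and $L$ has no cycle. A gap is \emph{regular} if its ports lie on two chords whose other ends also form a gap.

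Cut the cyclic order at all irregular gaps. Each resulting interval is either the port of a stub, or is mapped monotonically by the chords onto one of these intervals. The image is a different interval, since otherwise a chord would join the two middle ports. The set of chords between two such intervals is a \emph{band}, and its \emph{width} is its number of chords. The bands partition the chords, and there are no more bands than irregular gaps.

\subsection{There are few bands}

\begin{lemma}\label{lem:bands}
A window has $2^{\bigO(k\log k)}$ irregular gaps.
\end{lemma}
\begin{proof}
Consider an irregular gap between strands $i$ and $i+1$ whose ports lie on chords, leading to strands $j$ and $j'$ respectively. Suppose that $i,i+1,j,j'$ all lie in $[2t+1,n-2t]$. All but $\bigO(t)$ irregular gaps are of this kind. Associate with the gap three \emph{runs} of strands:
\[i-2t,\dots,i+1+2t;\qquad j-1,j,j+1;\qquad j'-1,j',j'+1.\]
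Join strands $i$ and $j$ with their chord into one subpath, and do the same for $i+1$ and $j'$. The gap then has $m=4t+6$ labelled subpaths, which may overlap. Consecutive strands of the runs define a tree on the labels, and each edge of this tree is witnessed by a rung.

Let $\beta=3m^3$, and suppose that the number of such gaps exceeds a sufficiently large multiple of $t^2(2k)^m\beta(2m^2\beta)^m=2^{\bigO(k\log k)}$. Each strand is associated with $\bigO(t)$ gaps. So we can keep a fraction $\Omega(1/t^2)$ of the gaps, no two of which share a strand. We now make the sequence of each label monotone, following the tree. For each label we lose a factor $k$ to fix its path and a factor $2$ in Lemma~\ref{lem:mono}.

Lemma~\ref{lem:hom} gives a bundle of length $\beta$ in which each slab contains all labelled subpaths of one gap. We write $\rho(x)$ for the row containing the strand in position $x$ of a run. It does not depend on the slab. We have $\rho(i)=\rho(j)$ and $\rho(i+1)=\rho(j')$, and consecutive strands of a run lie in rows that are adjacent in the shape.

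A \emph{rotation} is a cyclic permutation $(\rho(x)\,\rho(x+1)\cdots\rho(y))$ of distinct rows, where $x,\dots,y$ is part of a run, or the inverse of one. There are at most $2m^2$ rotations and transpositions, each of order at most $m$. By Lemma~\ref{lem:pump}, some slab has no detour inducing any of them. We work in this slab and show that its gap is regular.

The slab has no crossing rungs. Consecutive strands are joined by rungs from two different slabs of the window, and these do not cross. Hence the rows traverse all strands of a run in the same direction, either all from $-$ to $+$ or all from $+$ to $-$.

\smallskip\noindent\emph{Claim 1: The strands of a run lie in distinct rows.}
Otherwise take $x<y$ in a run with $\rho(x)=\rho(y)$ and $y-x$ minimum. By symmetry, the run is traversed from $-$ to $+$. If strand $x$ precedes strand $y$ in their row, use Lemma~\ref{lem:flex} to join $z^-$ to $(z+1)^+$ for $x\le z<y$, and discard the part of the row between the two strands. If $y$ precedes $x$, join $(z+1)^-$ to $z^+$ instead. In both cases we get a detour inducing a rotation, a contradiction.\hfill$\diamond$

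\smallskip\noindent\emph{Claim 2: The rows $\rho(i)$ and $\rho(i+1)$ have degree two in the shape.}
By Claim~1, the first run gives a path in the shape. Suppose that $\rho(i)$ has a third neighbour $v$. If $v$ is not among $\rho(i-t),\dots,\rho(i+t)$, the shape contains $\mathsf T$ with pendant vertex $v$. Otherwise, say, $v=\rho(i+a)$ with $2\le a\le t$. The shape then contains $\mathsf T$ with arms $\rho(i-1),\dots,\rho(i-t)$ and $\rho(i+a),\dots,\rho(i+a+t-1)$ and pendant vertex $\rho(i+1)$. This contradicts Lemma~\ref{lem:shape}. The other cases are symmetric.\hfill$\diamond$

\smallskip
Both chords leave the strands $i$ and $i+1$ on the same side. After possibly reversing the bundle, $j$ is thus the next strand after $i$ in its row, and $j'$ is the next strand after $i+1$. By the claims, some $a\in\{j-1,j+1\}$ lies in the row $\rho(i+1)$, and some $a'\in\{j'-1,j'+1\}$ lies in the row $\rho(i)$.

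Suppose that $j$ and $j'$ are not consecutive strands, so that $a\ne j'$ and $a'\ne j$. We have $a\ne i+1$, since $j\ne i$ and $\rho(i+2)\ne\rho(i)$. Strand $a$ cannot precede strand $i+1$, since a rung between $j$ and $a$ would then cross a rung between $i$ and $i+1$. So $a$ comes after $j'$. Symmetrically, $a'$ comes after $j$. But then a rung between $j$ and $a$ crosses a rung between $a'$ and $j'$.

Thus $j$ and $j'$ are consecutive. They are traversed in the same direction, so the two chords enter them on the same side. The gap is regular, a contradiction.
\end{proof}

\subsection{There are few wide bands}
Given bands $B_1,\dots,B_b$, form a surface $\Sigma(B_1,\dots,B_b)$ by attaching a rectangle to $D$ for each band, twisted if necessary, so that the chords of the band run through it in parallel. All ports not in these bands lie on the boundary of the surface.

\begin{lemma}\label{lem:surface}
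Suppose that $K$ arcs of $\Sigma(B_1,\dots,B_b)$, with ends at ports outside these bands, form a routing. Then $|B_j|\le2\cdot3^{j-1}K$ for some $j\in[b]$.
\end{lemma}
\begin{proof}
Let $\gamma_j$ be an arc across the rectangle of $B_j$. Cutting along all these arcs leaves a disk. Apply Proposition~\ref{prop:ghr} to $\gamma_1$ and cut along it, which leaves at most $3K$ arcs. Continue with $\gamma_2$, and so on. After regluing, we have a routing with the same pairs of ends that crosses each $\gamma_j$ at most $2\cdot3^{j-1}K$ times.

If every band were wider than this, an isotopy would make the routing traverse each rectangle along a proper subset of its chords. The parts inside $D$ would form a routing that omits a chord, contrary to Lemma~\ref{lem:flex}.
\end{proof}

Let $b=30k^2$. A band is \emph{wide} if its width exceeds $2k^23^b$.

\begin{lemma}\label{lem:wide}
There are fewer than $b$ wide bands.
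\end{lemma}
\begin{proof}
Otherwise, let $\Sigma$ be the surface of $b$ wide bands. By Lemma~\ref{lem:surface}, it suffices to find a routing with at most $3k^2$ arcs in $\Sigma$. We use a standard fact: a family of disjoint closed disks in the interior of a surface can be moved onto any other such family of the same size by a homeomorphism that fixes the boundary.

Call the boundary components of $\Sigma$ \emph{holes}. Each alternates between sides of rectangles and parts of the boundary of $D$, which we call \emph{corners}. A hole is \emph{free} if it contains no port of a stub. Among the chords outside the chosen bands, a \emph{jump} is a chord with ends on different holes. A \emph{cross} is a pair of chords whose ends alternate around one hole.

\smallskip\noindent\emph{Claim: Every free hole with at most two corners has a cross or an end of a jump.}
Otherwise its ports are matched among themselves without crossings. No chord has both ends in one corner, since an innermost such chord would join the ports of a gap. If the hole has one corner, this corner therefore has no ports, and the outermost chord of the incident band joins the ports of a gap. This is impossible. If the hole has two corners, then all its chords run in parallel between them. The gap next to an incident band is then regular, contrary to the definition of a band.\hfill$\diamond$

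\smallskip
Let $g$ be the Euler genus of $\Sigma$. By Euler's formula, $g$ plus the number of holes is $b+1$. There are $2b$ corners, so $g$ plus the number of holes with at most two corners exceeds $b/3=10k^2$. At most $2k$ holes are not free. By the claim, one of the following two cases occurs.

\smallskip\noindent\emph{Case 1: At least $6k$ free holes contain an end of a jump.}
Let each such hole choose a jump, and hence a hole at its other end. A digraph of out-degree at most one is $3$-colourable. So we can select $2k'$ of these holes such that none of their jumps leads to a selected hole.

Consider the $2k'$ ends of these jumps on unselected holes. Match them to the $2k'$ ports of stubs by disjoint arcs of $D$. This is possible for any two disjoint sets of equal size on a circle. It remains to join the ends on the selected holes in prescribed pairs. Cap the selected holes with disks, draw $k'$ short disjoint curves away from the arcs already drawn, and move small disks at their ends onto the caps. This gives a routing with $3k'$ arcs.

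\smallskip\noindent\emph{Case 2: The number of free holes with a cross, plus $\lfloor g/2\rfloor$, is at least $\binom k2$.}
The surface contains $\lfloor g/2\rfloor$ disjoint M\"obius bands or one-holed tori whose removal leaves it connected. Each of these, like each hole with a cross, allows two paths to pass each other. Replace $\binom k2$ of these objects by disks.

The new surface contains a disk with all ports of stubs on its boundary. Draw the $k'$ required connections in it, in general position and with at most $\binom k2$ crossings. By a homeomorphism, put each crossing in its own replacement disk and keep the curves out of the other replacement disks. Restore the objects and use them to resolve the crossings. This gives a routing with at most $k+2\binom k2=k^2$ arcs.
\end{proof}

\subsection{Windows are small}

\begin{lemma}\label{lem:window}
There is an integer $N=N(k)=2^{\bigO(k^2)}$, with $N\ge8t^3$, such that $H$ has no window of order $N$.
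\end{lemma}
\begin{proof}
Consider a window of order $n$, and let $B_1,\dots,B_a$ be its wide bands, where $a<b$. Let $s_0$ be $k'$ plus the number of chords in all other bands, and let $s_i=s_0+|B_1|+\dots+|B_i|$. Then $s_a=n$. By Lemma~\ref{lem:bands}, $s_0=2^{\bigO(k^2)}$.

For $i<a$, the linkage $L$ itself gives a routing with $s_i$ arcs in $\Sigma(B_{i+1},\dots,B_a)$. Number the bands by non-decreasing width. By Lemma~\ref{lem:surface}, there is $d\ge1$ with $|B_{i+d}|\le2\cdot3^{d-1}s_i$, and so
\[s_{i+d}\le(1+2d\,3^{d-1})s_i\le6^ds_i.\]
Iterating from $i=0$ gives $n\le6^as_0=2^{\bigO(k^2)}$.
\end{proof}

\section{How to comb a linkage}\label{sec:comb}
With $N$ as in Lemma~\ref{lem:window}, set
\[w=tN,\qquad R=kN(40w^3w!)^{w-1},\qquad h=2N\lceil\log_2R\rceil+2w+1.\]
Since $\log R=\bigO(w^2\log w)$, we have $h=2^{\bigO(k^2)}$.

\subsection{Vital linkages have few disjoint subgraphs of large treewidth}

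\begin{lemma}\label{lem:pieces}
A graph $H$ with a vital linkage $L$ of size at most $k$ does not contain $R$ disjoint connected subgraphs of treewidth at least $w$.
\end{lemma}
\begin{proof}
Suppose that it does, and call these subgraphs \emph{pieces}. For each $j\in[w]$ we construct a bundle of order $j$ and length $\beta_j=N(40w^3w!)^{w-j}$. Its shape will be connected, and its slabs will be assigned distinct pieces that they meet.

This suffices. By Lemma~\ref{lem:shape}, a spanning tree of the last shape has fewer than $t$ leaves. It therefore has a path on $w/t=N$ vertices, which gives a window of order $N$.

For $j=1$, take a path of $L$ that meets $R/k=\beta_1$ pieces. Now suppose that we have the bundle of order $j<w$. Merge its slabs into groups of $40w^3\beta_{j+1}$ consecutive slabs. By Lemma~\ref{lem:pump}, some merged slab $J$ has no detour. Below, ``slab'' means an original slab in $J$, and rows are restricted to $J$.

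We first sweep $J$, using an argument that goes back to~\cite{RS21}. Keep one current vertex in each row, initially the first. Advance a row by one step when its current vertex has no rung to a vertex beyond the current vertex of another row. If no unfinished row can advance, then each has such a rung to another unfinished row, and a directed cycle of these rungs gives a detour. So the sweep finishes. It yields a path decomposition of $J$ with bags of size at most $j+1$, in which the vertices of each row appear and disappear in order.

In particular, no piece is contained in $J$. Discard the at most $2j$ pieces that contain an end of a row. Each remaining piece assigned to a slab contains a path in $J$ from that slab to an end of a rung of the piece that leaves $V(J)$. These paths are disjoint, and so are these rungs.

At most $4j+5$ of the paths end in any one slab $S$. To see this, let $X$ be the first bag that meets $S$. An earlier slab that misses $X$ is connected and has a vertex in a bag before $X$. So it lies entirely before $X$, and its path to $S$ must meet $X$. Hence at most $2|X|\le2j+2$ of the paths come from earlier slabs. The same holds for later slabs, using the last bag that meets $S$.

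We thus have at least $(40w^3\beta_{j+1}-2j)/(4j+5)\ge4w^2\beta_{j+1}$ rungs that leave $V(J)$, start in distinct slabs, and belong to distinct pieces. There are $j\le w$ rows, and $L-V(J)$ has at most $j+k\le2w$ components. By the pigeonhole principle and Lemma~\ref{lem:mono}, $\beta_{j+1}$ of the rungs join one row to one component monotonically. Add that component as a new row. Merge slabs so that each contains one of these rungs, and assign to each the piece of its rung. This completes the step.
\end{proof}

\subsection{Minimal linkages have low mountains and few rivers}
The notions in this subsection are adapted from~\cite{GST}. Let $\Lambda$ be a closed annulus with boundary curves $\partial^-$ and $\partial^+$. Let $C_1,\dots,C_p$ be disjoint cycles drawn concentrically in its interior, in this order from $\partial^-$, and let $C$ be their union.

Let $L$ be a linkage of size at most $k$ with no terminal in $\Lambda$. We assume that the part of $L\cup C$ in $\Lambda$ is drawn without crossings, and that $L$ enters and leaves $\Lambda$ only through its boundary, transversally and at inner points of edges. For a partially $\Delta$-embedded graph, we obtain such a $\Lambda$ by adding two collars to $\Delta$, in which the edges of $L$ leaving $\Delta$ run radially.

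We call $L$ \emph{minimal} if no equivalent linkage in $L\cup C$ has fewer edges outside $C$. Every $L$ has an equivalent minimal linkage in $L\cup C$.

\paragraph{Mountains, valleys, and rivers.}
A component of $L\cap\Lambda$ is a \emph{mountain} if both its ends are on $\partial^-$, a \emph{valley} if both are on $\partial^+$, and a \emph{river} otherwise. The \emph{height} of a mountain is the largest $i$ such that it meets $C_i$, or $0$ if there is none. A mountain cuts off a closed disk from $\Lambda$, which we call its \emph{disk}. Disks of mountains are nested or disjoint. A mountain is at least as high as any mountain in its disk.

\begin{lemma}\label{lem:minimal}
If $L$ is minimal, then no mountain meets $C_h$ and no valley meets $C_{p+1-h}$. If moreover $p\ge2h+N$, then there are fewer than $N$ rivers.
\end{lemma}
\begin{proof}
Contract all common edges of $L$ and $C$, keeping each $C_i$ as a closed curve. Call a component of $C_i\setminus L$ a \emph{link} if it has two distinct ends on $L$. By minimality,
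\begin{equation}\label{eq:link}
\text{no link has both ends on the same path of }L.
\end{equation}
Let $H$ consist of the contracted $L$ and an edge for each link, with parallel edges identified. Any other equivalent linkage in $H$ omits an edge of $L$, and so lifts to a linkage with fewer edges outside $C$. Thus $L$ is vital in $H$, and Lemmas~\ref{lem:window} and~\ref{lem:pieces} apply.

\smallskip\noindent\emph{Claim 1: Let $Q_1,\dots,Q_N$ be nested mountains or consecutive rivers, all meeting $C_{a+N}$, where $a\ge1$. Then, for some $i<N$, the open strip between $Q_i$ and $Q_{i+1}$ contains a point of $L$ on one of $C_a,\dots,C_{a+N-1}$.}

Suppose not. Direct the $Q_i$ in parallel, starting from $\partial^-$. For $a\le l<a+N$, the curve $C_l$ meets the $i$-th strip. By~\eqref{eq:link}, it does so only in links from $Q_i$ to $Q_{i+1}$. Let $e_{i,l}$ be the first of these links along the strip.

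The part of the strip before $e_{i,l}$ is incident with $\partial^-$ and has no point of $C_l$ in its interior. Its closure therefore misses $C_{l+1}$. Hence, on each $Q_i$, the ends of $e_{i-1,l}$ and $e_{i,l}$ precede those of $e_{i-1,l+1}$ and $e_{i,l+1}$, whenever these are defined. Dividing the $Q_i$ accordingly gives a window of order $N$, a contradiction.\hfill$\diamond$

\smallskip\noindent\emph{Claim 2: The disk of a mountain $Q$ of height $a\ge2$ contains another mountain of height at least $a-1$.}

The interior of the disk is connected and has points on both sides of $C_{a-1}$. Also, $Q$ meets $C_{a-1}$ at least twice. So the interior contains an open arc of $C_{a-1}$ with distinct ends on $Q$. By~\eqref{eq:link}, this arc contains a point of $L$.\hfill$\diamond$

\smallskip\noindent\emph{Claim 3: If $a>2N$, the disk of a mountain of height at least $a$ contains two mountains of height at least $a-2N$ with disjoint disks.}

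Otherwise all mountains of height at least $a-2N$ in this disk form a nested sequence $Q_1,Q_2,\dots$, starting with the given mountain. By Claim~2, $Q_i$ exists and has height at least $a-i+1$ for each $i\le N$. This contradicts Claim~1 for the cycles $C_{a-2N+1},\dots,C_{a-N}$.\hfill$\diamond$

\smallskip
Suppose that a mountain meets $C_h$. Iterating Claim~3 gives $R$ mountains of height at least $2w+1$ with disjoint disks. By Claim~2, each of these disks contains nested mountains $Q_1,\dots,Q_{w+1}$ of height at least $w+1$. For each $l\in[w+1]$, follow $C_l$ from $Q_{w+1}$ until it first meets $Q_1$. The resulting path $Z_l$ stays in the disk and meets every $Q_i$.

The sets $Q_i\cup Z_l$ are connected and pairwise intersect, and no $w$ vertices meet them all. They form a bramble, so their union has treewidth at least $w$. The $R$ disks thus contradict Lemma~\ref{lem:pieces}. Valleys are symmetric.

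Finally, if $p\ge2h+N$, then only rivers meet $C_h,\dots,C_{h+N-1}$. By Claim~1 there are fewer than $N$ rivers.
\end{proof}

\subsection{Combing the linkage: proof of Theorem~\ref{thm:comb}}
Let $f(k)=2(h+N+N^2)$. Replace $L$ by an equivalent minimal linkage in $L\cup C$, which adds nothing outside $\Delta$. By Lemma~\ref{lem:minimal}, there are $d<N$ rivers, and no mountain or valley meets the annulus between $C_h$ and $C_{p+1-h}$. If $d=0$, we are done. Otherwise choose $d+1$ rails indexed by $I$, and call $d$ of them \emph{active}. Regard each river as a path of $G$ from $C_1$ to $C_p$.

Let $a=h+d$. Consider the union of the following subgraphs:
\begin{itemize}
\item the initial parts of the rivers, up to their first vertices on $C_a$;
\item the cycles $C_h,\dots,C_a$;
\item the parts of the active rails between $C_h$ and $C_a$.
\end{itemize}
Any set of fewer than $d$ vertices misses one river, one of these cycles, and one active rail. By Menger's theorem, this union contains $d$ disjoint paths from the starts of the rivers to the vertices at which the active rails leave $C_a$ towards $C_{a+1}$. They avoid all mountains and valleys. Symmetrically, link the other ends of the rivers to the active rails at $C_{p+1-a}$.

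Joining the two families along the active rails gives $d$ disjoint paths across $\Delta$. Such paths preserve cyclic order, so they match the ends of the rivers correctly up to a cyclic shift. We remove the shift using the spare rail.

In one \emph{move}, the path on the chosen rail that cyclically precedes the empty chosen rail follows a cycle to that empty rail. After $d+1$ moves, made on consecutive cycles, the paths are back on the active rails and are shifted by one position. So fewer than $d^2$ moves correct any shift. We make them on $C_{a+1},\dots,C_{a+d^2}$. Since $a+d^2\le(p-s)/2$, the paths follow the active rails through the $s$ central cycles. Substituting these paths for the rivers gives $\tilde L$.\qed

\subsection{The linkage function: proof of Theorem~\ref{thm:ul}}
We use the polynomial Grid Theorem~\cite{CC} together with the Flat Wall Theorem~\cite{KTW}, in terms of renditions (see also~\cite{SST}).

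\begin{proposition}\label{prop:flat}
There is a polynomial $\pi$ such that, for all $t$ and $r$, every graph $G$ of treewidth at least $\pi(t+r)$ has a $K_t$-minor, or has a set $A$ of at most $\pi(t)$ vertices and an $r$-wall $W$ that is flat in $G-A$.
\end{proposition}

Flatness provides a separation $(X,Y)$ of $G-A$ with $V(W)\subseteq Y$, where $X\cap Y$ lies on the perimeter of $W$ and includes its pegs. The graph $G[Y]$ is an edge-disjoint union of \emph{flaps}. Each flap has a \emph{cell}, which is a closed disk inside a fixed disk $\Theta$, and at most three of its vertices are \emph{nodes}, placed on the boundary of the cell. Cells meet only in nodes. A vertex that lies in two flaps is a node of both, and the vertices of $X\cap Y$ are nodes on the boundary of $\Theta$.

Suppose that every linkage equivalent to $L$ spans $G$. Then $G$ has no $K_t$-minor, and each path of $L$ is induced. Apply Proposition~\ref{prop:flat} with $r=h\cdot\poly(k)$ sufficiently large. We show that its second outcome is also impossible, so that we may take $g(k)=\pi(t+r)$.

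\emph{Mark} the terminals and the neighbours of $A$ along $L$. There are $z\le2k+2|A|$ marked vertices. A flap is \emph{dirty} if it has a marked vertex that is not a node.

Every other flap can be drawn in its cell. Indeed, its non-node vertices are inner vertices of subpaths of $L$ between nodes. There are at most two such subpaths. If there are two, they share a node and the flap is an induced path. If there is one, the flap is an induced path together with at most one more node and its edges. If there is none, the flap has at most three vertices. Draw all these flaps.

Choose a subwall $W'$ of height $\Omega(r/z)$ that avoids the perimeter of $W$, the marked vertices, and the nodes of dirty flaps. It is joined to $X\cap Y$ by four disjoint paths, so it is not contained in a flap. Being connected, it misses all dirty flaps and is therefore drawn in $\Theta$.

View $\Theta$ as part of a sphere. Each dirty cell, each marked node, and the exterior of $\Theta$ lies in one face of $W'$. There are at most $z+1$ of these objects. Take $z+2$ disjoint subwalls of $W'$, each with $h$ nested layers. The disks formed by their bricks are disjoint, so one of them contains none of the objects. In this disk $L$ is drawn without crossings, has no terminal, and enters only through the outer layer.

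Add a collar to this disk and delete a small open disk that misses $L$ from inside the innermost layer. This gives an annulus $\Lambda$ in which there are only mountains. By Lemma~\ref{lem:minimal}, an equivalent minimal linkage misses the $h$-th layer, a contradiction.\qed

\section{Lower bounds}\label{sec:lower}
We draw $15n+6$ curves in a disk and choose a smaller disk that contains none of their crossings. We then show that, whatever plane graph is placed in the smaller disk, a solution must connect the boundary of that disk as the curves do.

\subsection{The construction}

\paragraph{Three grids.}
For each $\tau\in\{1,2,3\}$, take the rectangle $[0,n(\tau+1)+2]\times[0,2n+2]$. Draw in it the horizontal curves $y=1,\dots,2n+1$ and the vertical curves $x=1,\dots,n(\tau+1)+1$, from side to side. Glue the three rectangles to a central disk along short boundary arcs at their lower left corners. We obtain a disk $\Theta$ with a family $\mathcal D$ of $15n+6$ curves. Their ends are the terminals. Two curves cross, exactly once, if and only if their ends alternate on the boundary of $\Theta$.

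In rectangle $\tau$, for even $y\in[2n]$ and $0\le a<n$, call the segment at height $y$ from $x=a(\tau+1)+2$ to $x=(a+1)(\tau+1)$ a \emph{core of type $\tau$}. It contains $\tau$ crossings. There are $n^2$ cores of each type.

\paragraph{The first disk.}
Draw three \emph{snakes} from the centre of the central disk, one into each rectangle. A snake climbs the left margin to height $2+\frac12$, travels to the right margin, climbs to height $4+\frac12$, travels back, and so on, for $n$ traversals. While travelling at height $y+\frac12$, it dips to run along each core at height $y$, and rises again before the next vertical curve. Let $\Omega_0$ be a thin closed neighbourhood of the three snakes. It is a disk.

For a disk $\Omega\subseteq\Omega_0$, we call the pieces of the curves of $\mathcal D$ inside $\Omega$ its \emph{arcs}, and the pieces outside its \emph{wires}. For $\Omega_0$ we have the following.
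\begin{enumerate}
\item[(F1)] Every wire contains a terminal or is connected, through crossings, to a wire that does.
\item[(F2)] The $\tau+1$ arcs through a core of type $\tau$ form a \emph{socket of type $\tau$}. All other arcs are \emph{plain}, meaning that they cross nothing. The sockets of each type are ordered along their snake, and a vertical arc of each socket separates all later sockets from the centre.
\end{enumerate}
To check (F1), note that each odd horizontal curve has a wire that contains a terminal and all crossings of the curve. Every vertical wire crosses one of these, and every horizontal wire without a terminal crosses a vertical wire.

The first arc met by each snake is plain. Let the \emph{coast} $K_\tau$ be a boundary interval of $\Omega_0$ around snake $\tau$ that contains the ends of all arcs met by this snake except the first. The three boundary intervals between the coasts are the \emph{zones}. Each coast has two adjacent zones and one opposite zone.

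\paragraph{Carving.}
Let $m=3n^2$. For $j=1,\dots,m$, we obtain a disk $\Omega_j$ from $\Omega_{j-1}$ as follows. Let $\tau\equiv j\pmod 3$, and let $S_j$ be the first remaining socket of type $\tau$. Choose a point $z_j$ in the zone opposite $K_\tau$ that is not the end of an arc. Let $w_j$ be the number of plain arcs that separate $z_j$ from $S_j$.

No arc of another remaining socket separates them. So there is a simple curve $\gamma_j$ from $z_j$ to a crossing of $S_j$ that crosses each of these $w_j$ arcs once and otherwise meets $\mathcal D$ only at its end. Remove a thin neighbourhood of the union of $\gamma_j$ and the core of $S_j$. The newly created boundary becomes part of the zone of $z_j$. The remains of $S_j$ become plain arcs. The coasts and the other sockets are unchanged.

By (F2), we have the following in $\Omega_{j-1}$.
\begin{enumerate}
\item[(F3)] Every later socket of type $\tau$ is separated from $z_j$ by the same $w_j$ plain arcs and also by an arc of $S_j$.
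\end{enumerate}
The final disk $\Omega_m$ contains no crossing.

\begin{lemma}\label{lem:growth}
There are two boundary points of $\Omega_m$ that are separated by at least $2^{n^2}$ arcs.
\end{lemma}
\begin{proof}
Let $n_\tau$ count the arcs with one end in each of the two zones adjacent to $K_\tau$. Initially each $n_\tau$ is $1$. A step of type $\tau$ cuts each of these $n_\tau$ arcs into two arcs, each with a new end in the opposite zone. So it creates $n_\tau$ arcs for each of the other two counts. An arc that already contributed to one of those counts still has a piece that does, whether or not it is cut. Hence both other counts increase by at least $n_\tau$.

Let $x_j$ be the value of $n_\tau$ in $\Omega_{j-1}$, where $\tau\equiv j\pmod3$. Then $x_{j+1}\ge x_j$ and $x_{j+2}\ge x_{j+1}+x_j\ge2x_j$. Thus $x_{m+1}\ge2^{\lfloor m/2\rfloor}\ge2^{n^2}$. Take one point on the corresponding coast and one in the opposite zone.
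\end{proof}

\subsection{Every solution follows the drawing}
Call a graph drawn in $\Theta$ \emph{admissible} if it coincides with $\mathcal D$ outside the interior of $\Omega_m$, has no vertices there except the terminals, and has no crossings inside $\Omega_m$.

\begin{lemma}\label{lem:force}
Let $L$ be a linkage with the pattern of $\mathcal D$ in an admissible graph. Then $L$ contains all wires of $\Omega_m$, and its pieces inside $\Omega_m$ join the same pairs of boundary points as the arcs of $\mathcal D$.
\end{lemma}
\begin{proof}
Two paths with alternating terminals must cross, and the graph has exactly as many crossings as there are such pairs. So $L$ uses every crossing, each alternating pair crosses exactly once, and there are no other crossings. We prove the statement for each $\Omega_j$ by induction.

\smallskip\noindent\emph{The disk $\Omega_0$.}
Name and direct the paths of $L$ like the curves of $\mathcal D$. The vertical paths of a rectangle are disjoint and each separates $\Theta$. So each horizontal path crosses them in the same order, and in the same sense, as in $\mathcal D$. The same holds with the roles exchanged.

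Call a wire \emph{correct} if $L$ uses it in the same path and direction as $\mathcal D$, and each of its crossings is between the same two paths as in $\mathcal D$. By the previous paragraph, a wire with a terminal is correct, and so is a wire that crosses a correct wire. By (F1), all wires are correct. Each contains a terminal or a crossing, so they occur along each path in the same order as in $\mathcal D$. This proves the statement for $\Omega_0$.

\smallskip\noindent\emph{From $\Omega_{j-1}$ to $\Omega_j$.}
Identify the pieces of $L$ in $\Omega_{j-1}$ with the arcs of $\mathcal D$ that have the same ends. The counting argument above applies in $\Omega_{j-1}$. So two pieces cross precisely when their ends alternate, and then they cross once. Thus the crossing graph of the pieces consists of isolated vertices and one star $K_{1,\tau}$ for each remaining socket of type $\tau$.

A core of type $\tau$ uses $\tau$ edges of a single star, and different cores use different edges. For each type there are as many remaining cores as sockets. So the cores of type $3$ use up the stars of type $3$. The cores of type $2$ then use up the stars of type $2$, and likewise for type $1$. In particular, the core removed in step $j$ contains, in $L$, all crossings of a socket of its own type.

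The curve $\gamma_j$ runs from $z_j$ to this core and meets the graph in only $w_j$ points before its end. By (F3), the socket must be $S_j$. Moreover, $\gamma_j$ must cross each of the $w_j$ separating plain pieces of $L$ exactly once, in their order from $z_j$, and no other piece. So each wire across $\gamma_j$ lies in the same piece as in $\mathcal D$. It also has the same direction, since $\gamma_j$ crosses this piece away from the side of $z_j$.

Finally, $\gamma_j$ and the pieces of $L$ that form $S_j$ make up a tree whose leaves are on the boundary of $\Omega_{j-1}$. The cyclic order of its legs around the core is the cyclic order of its leaves, and $\gamma_j$ ends at $z_j$. So each leg reaches the same boundary point as in $\mathcal D$. This accounts for all new wires and proves the statement for $\Omega_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:low}}
Let $u$ and $v$ be the points given by Lemma~\ref{lem:growth}, and let $M'\ge M$ be the number of arcs that separate them.

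\paragraph{Parts (a) and (b).}
Draw any number of internally disjoint curves from $u$ to $v$ in $\Omega_m$, each crossing these $M'$ arcs once and no other arc. Make the intersection points vertices. Along each new curve, keep the parts between consecutive vertices as edges, and call the resulting path a \emph{column}. Together with $\mathcal D$, the columns form an admissible graph $G$ that contains a grid with $M'$ rows. The curves of $\mathcal D$ form a spanning linkage $L$.

By Lemma~\ref{lem:force}, an equivalent linkage has $M'$ disjoint pieces that separate $u$ from $v$. Each piece meets every column, and a column has only $M'$ vertices. So each piece has exactly one vertex in each column, and no column edge is used. Hence $L$ is vital. With $M'$ columns the treewidth is at least $M'$, which proves (a).

For (b), take $2p+q$ columns. Since $2p\le M'$, the grid contains $p$ concentric rectangles that are crossed by $q$ vertical rails along their top sides. The only linkage equivalent to $L$ is $L$ itself. It contains the bottom vertices of the central rectangle, and these lie on no rail.

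\paragraph{Part (c).}
Add two short curves in $\Omega_m$, disjoint from $\mathcal D$ and from each other, from new terminals $u$ and $v$ to new interior terminals $u'$ and $v'$. Choose a disk in the interior of $\Omega_m$ that contains $u'$ and $v'$. Around it, draw $p$ concentric cycles and $q$ radial rails in general position, with each rail meeting each cycle in one point. Make all new intersection points vertices, and subdivide edges inside $\Omega_m$ if needed to keep the graph simple. The $15n+8$ curves form a $\Delta$-avoiding linkage.

In an equivalent linkage, Lemma~\ref{lem:force} applies to the $15n+6$ old paths. They use all wires, so the two new paths stay in $\Omega_m$. Each of the $M'$ pieces that separate $u$ from $v$ therefore also separates $u'$ from $v'$. It must enter the inner disk, and so it meets the central cycle. These pieces are disjoint, and each rail has just one vertex on that cycle. Hence $(1,I)$-confinement requires $|I|\ge M'\ge M$.\qed

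\end{document}
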